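\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gerX}{\mathfrak{X}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PU}{PU}
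\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Overconvergence and classicality: a converse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider curves, and more generally compact ball quotients, that carry a projective structure and a lift of Frobenius preserving it. These data suffice to define $p$-adic modular forms and an operator $\U$. We prove that if a single non-constant eigenform of finite slope is algebraic, then the variety is arithmetic. For curves with a versal $p$-divisible group we also show that Coleman's classicality theorem, in any one even weight $\geq 8$, forces the existence of an Atkin--Lehner automorphism. We obtain curves with many overconvergent eigenforms of small slope, all of them transcendental.
\end{abstract}

\section{Introduction}

Coleman's theorem \cite{Col} says that an overconvergent modular eigenform whose slope is small compared with its weight is a classical modular form. It has been extended to large classes of Shimura varieties \cite{BPS,BP}, and for $\GL_2$ there are now criteria in which a condition on the Galois representation replaces the one on the slope \cite{Pan,Jia}.

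Building on Buzzard's analytic continuation \cite{Buz}, Kassaei \cite{Kas} proved the theorem for abstract systems of curves satisfying a list of geometric axioms. His proof needs neither a moduli problem nor Hecke operators away from $p$. This raises the question of whether classicality is an arithmetic phenomenon at all. The question has content, because much of the $p$-adic geometry of modular curves is found on curves that are not arithmetic. Mochizuki \cite{Mo1} showed that a general curve of genus at least two in odd characteristic has a lift with an ordinary locus and a canonical lift of Frobenius on it. Fermat curves carry $p$-divisible groups that cannot be told apart, on any residue disc, from that of the universal elliptic curve. There are similar examples in dimension two.

We show that classicality is arithmetic in a strong sense. Our varieties $X$ are defined over a $p$-adic field and are, over $\CC$, quotients $\Gamma\backslash\BB^n$ of the ball. For $n=1$ this only means that the genus is at least two. The main result, Theorem \ref{thm:main}, implies the following.

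\medskip
\noindent\emph{If one non-constant $p$-adic eigenform of finite slope on $X$ is algebraic over the function field, then $\Gamma$ is an arithmetic lattice.}
\medskip

Classical forms of any level at $p$ are algebraic. So on a non-arithmetic $X$ no non-constant eigenform of finite slope is classical. This is not for lack of eigenforms. On a curve with a versal $p$-divisible group, the number of overconvergent eigenforms of small slope in each even weight $\geq4$ is at least $p/(p+1)$ times the dimension of the classical space (Proposition \ref{prop:count}).

For such curves we prove two further results. The eigenvalue zero can be allowed in the statement above (Proposition \ref{prop:zero}). And if Coleman's theorem holds in one even weight $\geq8$, then the curve of level $\Gamma_0(p)$ has an automorphism exchanging its two ordinary loci (Theorem \ref{thm:w}). Such an automorphism is postulated in axiom A2.4 of \cite{Kas}, so that axiom cannot be dispensed with. The situation may be compared with the expectation of Phillips and Sarnak \cite{PS} that Maass cusp forms are plentiful only for arithmetic groups.

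We use several ideas from earlier work. Mochizuki observed that his Frobenius lifts resemble Hecke correspondences, and used Margulis's commensurator theorem to show that most curves have no true ones \cite{Mo1,Mo2}. Characterizations of Shimura curves by correspondences go back to Ihara \cite{Iha}; see also \cite{Kri}. In those works an algebraic correspondence is the hypothesis, whereas we have to produce one from a single eigenform. We do so by reading the eigenvalue equation as an algebraic relation between the branches of the inverse of Frobenius. These branches solve the same Schwarzian equation, and a relation among several solutions must come from a relation between two of them. This is the ``geometric triviality'' of \cite{CFN}. We derive the version we need from the Ax--Schanuel theorem of \cite{BCFN}. The count of small slope forms follows Coleman's cohomological method.

Our results are converse theorems. They give no new classicality criterion on Shimura varieties, and they do not show that $\Gamma$ is a congruence subgroup.

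In \S2 we give the set-up, construct $\U$, and count eigenforms on curves. In \S3 we study algebraic relations between projective charts. In \S4 we prove the main theorems, and in \S5 we apply them to Fermat curves, to Mochizuki's curves and to Deligne--Mostow surfaces.

\section{Overconvergence}

\subsection{Set-up}

Let $L$ be a finite extension of $\QQ_p$ with ring of integers $\calO$ and residue field $\FF_q$. Normalize $\val(p)=1$, and fix an isomorphism of fields $\bar L\cong\CC$. Let $n\geq1$ and $G=\PGL_{n+1}$.

A \emph{projective structure} on a smooth $n$-dimensional variety in characteristic zero consists of a $G$-torsor $P$ with an integrable connection, and a section $s$ of the associated $\PP^n$-bundle whose covariant derivative is everywhere an isomorphism. In a horizontal trivialization of $P$ at a point, either formal or complex analytic, $s$ becomes a local isomorphism to $\PP^n$. We call this a \emph{developing map}. It is unique up to $G$. An \'etale map is \emph{projective} if it pulls back developing maps to developing maps.

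Let $X$ be a scheme over $\calO$, with special fibre $X_0$ and formal completion $\gerX$. We make the following assumptions.

\begin{itemize}
\item[\bf A1\ ] $X$ is smooth and projective over $\calO$, with geometrically connected fibres of dimension $n$, and $X(\CC)=\Gamma\backslash\BB^n$ for a torsion-free cocompact lattice $\Gamma\subset\PU(n,1)$.

\item[\bf A2\ ] $X_L$ has a projective structure whose monodromy over $\CC$ is Zariski dense in $G$.

\item[\bf A3\ ] There are a non-empty open $\gerX^\circ\subset\gerX$ and an $\calO$-morphism $\varphi:\gerX^\circ\to\gerX^\circ$ lifting the $q$-power Frobenius. On the rigid generic fibre $X^\circ$ of $\gerX^\circ$, the map $\varphi$ is \'etale and projective.
\end{itemize}

The space $X^\circ$ is smooth and geometrically connected, and $\varphi$ is finite of degree $q^n$.

\begin{rem}\label{rem:dense}
The projective structure need not be the one given by $\BB^n\subset\PP^n$. For $n=1$ the density in {\bf A2} is automatic. If it failed, then over a finite \'etale cover, of genus $g\geq2$, the $\PP^1$-bundle would have a horizontal section $s'$. On this ruled surface $s'^2=0$, $s^2=2-2g$ and $(s-s')^2=0$. Hence $s\cdot s'=1-g<0$, which is impossible for distinct irreducible curves.
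\end{rem}

Let $\Fr\to X_L$ be the $\GL_n$-torsor of frames of the tangent bundle, and $\Fr^\circ$ its analytic restriction to $X^\circ$. Since $\varphi$ is \'etale, it induces a finite \'etale map $d\varphi:\Fr^\circ\to\Fr^\circ$. We allow finite extensions of $L$ without mention.

\begin{defn}
Let $(\kappa,E)$ be an algebraic representation of $\GL_n$. A \emph{$p$-adic form of weight $\kappa$} is an analytic map $f:\Fr^\circ\to E$ with $f(e\gamma)=\kappa(\gamma)^{-1}f(e)$ for $\gamma\in\GL_n$. We set
\[
(\U f)(e)=\sum_{d\varphi(e')=e}f(e').
\]
We say that $f$ has \emph{finite slope} if $A(\U)f=0$ for some polynomial $A$ with $A(0)\neq0$. We say that $f$ is \emph{algebraic} if its coordinates are algebraic over $\bar L(\Fr)$, and \emph{transcendental} otherwise. We say that $f$ is \emph{constant} if it is constant as a map.
\end{defn}

Forms of weight $\det^{-k}$ are the sections of $(\Omega^n)^{\otimes k}$ over $X^\circ$, and $\U$ is the trace along $\varphi$. If $\kappa$ is irreducible and non-trivial, the only constant form is zero. A form obtained from an algebraic section on a finite cover of $X_L$, by pulling back along a section of that cover over $X^\circ$, is algebraic.

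\begin{rem}
For a modular curve, ignoring the cusps, $X^\circ$ is the ordinary locus and $\varphi$ is division by the canonical subgroup. The projective structure comes from the Gauss--Manin connection. Sections of $\Omega^{\otimes k}$ are forms of weight $2k$, and Atkin's operator on them is $\U_p=p^{k-1}\U$. Classical forms of level $\Gamma_0(p^m)$ are algebraic for every $m$.
\end{rem}

\subsection{Set-up: versal $p$-divisible groups}\label{ss:versal}

Take $\calO=\ZZ_p$ and let $X$ satisfy {\bf A1}. Let $\calG$ be a $p$-divisible group over $\gerX$ of height $n+1$ and dimension one. Its contravariant Dieudonn\'e crystal gives a vector bundle $H$ with an integrable connection and a Hodge line $\omega\subset H$. These are algebraic by formal GAGA. We call $\calG$ \emph{versal} if the Kodaira--Spencer map $T_X\to\Hom(\omega,H/\omega)$ is an isomorphism over $\ZZ_p$. In that case the bundle of lines in $H$, with its section $\omega$, is a projective structure on the generic fibre.

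\begin{lemma}\label{lem:lift}
Let $\calG$ be versal. Let $R$ be a $p$-adically complete ring, and $I$ an ideal such that $p\in I$ and $I^N\subset pR$ for some $N$. Let $\calK$ be a $p$-divisible group over $R$. Every pair consisting of a point $x_0\in X(R/I)$ and an isomorphism $x_0^*\calG\cong\calK\otimes R/I$ lifts uniquely to $R$.
\end{lemma}

\begin{proof}
It suffices to lift across a square-zero ideal $J$ in a ring where $p$ is nilpotent. The lifts of the point form a torsor under $T_X\otimes J$. By Grothendieck--Messing theory \cite{Mes}, the lifts of the $p$-divisible group form a torsor under $\Hom(\omega,H/\omega)\otimes J$, and they have no non-trivial automorphisms. Pulling back $\calG$ is equivariant for the Kodaira--Spencer map, so it is a bijection between the two torsors.
\end{proof}

In particular, the completed local rings of $X$ at geometric points of $X_0$ are universal deformation rings. So the ordinary locus $\gerX^\circ$ is non-empty.

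\begin{prop}\label{prop:A3}
If $\calG$ is versal, then {\bf A3} holds on the ordinary locus.
\end{prop}

\begin{proof}
The multiplicative part $C\subset\calG[p]$ over $\gerX^\circ$ lifts the kernel of Frobenius, so $\calG/C$ reduces to $\Frob^*\calG$. Lemma \ref{lem:lift} gives a lift $\varphi$ of Frobenius with $\varphi^*\calG\cong\calG/C$. On $X^\circ$, the isogeny $\calG\to\varphi^*\calG$ induces a horizontal isomorphism $\varphi^*H\to H$ taking $\varphi^*\omega$ to $\omega$. Comparing Kodaira--Spencer maps shows that $d\varphi$ is invertible, and $\varphi$ is then projective.
\end{proof}

\subsection{Overconvergence on curves}\label{ss:curves}

In this subsection $n=1$, the genus is $g$, and $\calG$ is versal. Assumptions {\bf A2} and {\bf A3} hold by Remark \ref{rem:dense} and Proposition \ref{prop:A3}. We also write $X$ for the rigid generic fibre, and $\Omega^k$ for $\Omega^{\otimes k}$.

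We have $\Omega\cong\omega^2\otimes(\det H)^{-1}$ and $\deg H=0$, so $\deg\omega=g-1$. The Hasse invariant has simple zeros by versality. Hence there are $(p-1)(g-1)$ supersingular points over $\bar\FF_p$. Let $X[0,r]$ be the affinoid on which the Hasse invariant has valuation at most $r$, for rational $0\leq r<1$.

Let $\pi:Y\to X$ be the finite \'etale cover of degree $p+1$ that classifies subgroups $C\subset\calG[p]$ of order $p$. It is an algebraic curve by GAGA. By \cite{TO}, locally on a formal model, $C$ is given by an equation $T^p=aT$ with $a$ dividing $p$. Put $\nu=1-\val(a)$. As in \cite{Kas}, write $YI$ for the locus where $\nu$ lies in an interval $I$.

By versality and the Serre--Tate theorem, the situation over each geometric residue disc is the same as for a modular curve. The following facts are therefore standard \cite{Kat,GK}.

\begin{itemize}
\item[(a)] The ordinary locus of $Y$ is $Y[0,0]\sqcup Y[1,1]$. Over each supersingular disc, $Y$ is an open annulus, and $\nu$ is the valuation of a parameter on it.
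\item[(b)] We have $\nu(\calG/C,\calG[p]/C)=1-\nu(\calG,C)$.
\item[(c)] For $r<p/(p+1)$ we have $\pi^{-1}X[0,r]=Y[0,r]\sqcup Y[1-r/p,1]$. The first piece maps isomorphically onto $X[0,r]$, and the second has degree $p$.
\end{itemize}

We identify $Y[0,r]$ with $X[0,r]$. A section of $\Omega^k$ on $X^\circ$ is \emph{overconvergent} if it extends to $X[0,r]$ for some $r>0$, and \emph{classical} if it extends to $Y$. The \emph{slope} of a generalized eigenform is the valuation of its eigenvalue for $\U_p=p^{k-1}\U$. Coleman's bound in this weight is $2k-1$.

Part of the Atkin--Lehner map always exists.

\begin{lemma}\label{lem:w}
There is an isomorphism $w:Y[0,1)\to Y(0,1]$ given by $(\calG,C)\mapsto(\calG/C,\calG[p]/C)$. It satisfies $\nu\circ w=1-\nu$, and $\pi w=\varphi$ on $Y[0,0]$.
\end{lemma}

\begin{proof}
On a small affinoid in $Y[0,1)$ the function $a$ is topologically nilpotent. Modulo $a$, the group $C$ is killed by Frobenius, so it is the kernel of Frobenius. Lemma \ref{lem:lift} with $I=(a)$ gives a map $u$ to $X$ lifting $\Frob\circ\pi$, with $u^*\calG\cong\pi^*\calG/C$. By uniqueness these maps glue. Set $w=(u,\calG[p]/C)$. This map is \'etale, by the argument of Proposition \ref{prop:A3}.

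Both $Y[0,1)$ and $Y(0,1]$ are open in the Berkovich curve $Y$. It therefore suffices to prove that $w$ is bijective on $K$-points for every complete algebraically closed $K/\QQ_p$. Let $(x',C')\in Y(0,1](K)$. Put $\calK=\calG_{x'}/C'$ and $C=\calG_{x'}[p]/C'$, so that multiplication by $p$ identifies $\calK/C$ with $\calG_{x'}$. Choose $b\in K$ with $0<p\val(b)<\nu(x',C')$. Then $\calG_{x'}\cong\calK^{(p)}$ modulo $b^p$.

Frobenius is an isomorphism $\calO_K/b\to\calO_K/b^p$. So $x'$ modulo $b^p$, with this identification, comes from a unique pair consisting of $x_0\in X(\calO_K/b)$ and $\calG_{x_0}\cong\calK\otimes\calO_K/b$. By the uniqueness in Lemma \ref{lem:lift}, the preimages of $(x',C')$ under $w$ are the points $(x,C)$ given by lifts of this pair to $\calO_K$. By the same lemma there is exactly one.
\end{proof}

By (a) and (c), $Y[0,1)$ is geometrically connected. By the lemma, so are $Y(0,1]$ and $Y$. Thus $Y$ has genus $g_Y$ with $g_Y-1=(p+1)(g-1)$, and for $k\geq2$
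\[
\dim H^0(Y,\Omega^k)=(p+1)(2k-1)(g-1).
\]

For $0<r<p/(p+1)$, the map $\pi w$ extends $\varphi$ to a finite \'etale map $X[0,r/p]\to X[0,r]$ of degree $p$. So $\U$ acts on $H^0(X[0,r],\Omega^k)$, and it is completely continuous because it factors through restriction to $X[0,r/p]$. It also acts on sections over $Y[0,1)$, by
\begin{equation}\label{eq:U}
(\U f)(x,C)=\sum_{D\neq C}(w_*f)(x,D),\qquad w_*=(w^{-1})^*.
\end{equation}
Here $\Omega_Y$ is identified with $\pi^*\Omega_X$. The sum makes sense by (a), and on $Y[0,0]$ it is the trace along $\varphi$.

\begin{prop}\label{prop:count}
Let $k\geq2$. The overconvergent generalized eigenforms in $\Omega^k$ of slope at most $k-\frac12$ span a space of dimension at least $p(2k-1)(g-1)$.
\end{prop}

\begin{proof}
Let $V=\Sym^{2k-2}H\otimes(\det H)^{1-k}$. This is a self-dual $F$-isocrystal of rank $2k-1$ on $X_0$, and it has slope zero at supersingular points. By {\bf A2} it has no non-zero global horizontal section. By Poincar\'e duality \cite{Ked}, $H^2_\rig(X_0,V)=0$ as well. So $H^1_\rig(X_0,V)=H^1_{\rm dR}(X,V)$ has dimension $(2k-1)(2g-2)$.

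Let $S\subset X_0$ be the supersingular locus and $X_0^\circ$ its complement. The Gysin sequence reads
\[
0\to H^1_\rig(X_0,V)\to H^1_\rig(X_0^\circ,V)\to H^0_\rig(S,V)(-1)\to0.
\]
The slopes of Frobenius $\Phi$ on the first term are symmetric under $\lambda\mapsto1-\lambda$, by duality. The last term has dimension $(2k-1)(p-1)(g-1)$ and slope one. Hence $p\Phi^{-1}$ has at least $p(2k-1)(g-1)$ eigenvalues of valuation at most $\frac12$ on the middle term.

That term is computed by the de Rham complex of $V$ on $X[0,r]$, in the limit as $r\to0$. The Frobenius structure $\varphi^*V\cong V$ is induced by the isogeny $\calG\to\varphi^*\calG$, so it respects the Hodge filtration. The trace along $\varphi$ acts on the complex, and its composite with $\varphi^*$ is $p$. It therefore induces $p\Phi^{-1}$ on cohomology.

The Kodaira--Spencer map identifies the smallest step of the filtration of $V$ with $\Omega^{k-1}$. It also shows that the connection maps $\mathrm{gr}^iV$ isomorphically onto $\mathrm{gr}^{i-1}V\otimes\Omega$ whenever both are non-zero. Every class is therefore represented by a section of $\Omega^k$. For small $r>0$ we get a surjection
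\[
H^0(X[0,r],\Omega^k)\to H^1_\rig(X_0^\circ,V)
\]
that carries $\U$ to $p\Phi^{-1}$. For $\alpha\neq0$, the source is the direct sum of the generalized $\alpha$-eigenspace and a subspace on which $\U-\alpha$ is bijective \cite{Ser}. So the map is surjective on generalized $\alpha$-eigenspaces, and the result follows.
\end{proof}

\section{Relations between projective charts}

In this section we work over $\CC$ and use only {\bf A1} and {\bf A2}.

\subsection{Linked charts}

Let $t_1,\dots,t_n$ be the coordinates on $\CC^n\subset\PP^n$. A \emph{chart} is a holomorphic germ $\psi:(\CC^n,0)\to X$ that is inverse to a developing map. The vector fields $\partial/\partial t_i$ lift it to a germ $e_\psi:(\CC^n,0)\to\Fr$. Let $K_\psi$ be the subfield of $\mathrm{Frac}\,\CC[[t]]$ generated by the elements of $\psi^*\CC(X)$ and their first partial derivatives. It is the function field of the Zariski closure of the image of $e_\psi$.

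\begin{defn}
Two charts $\psi,\psi'$ are \emph{linked} if the Zariski closure of the image of $(\psi,\psi')$ in $X\times X$ has dimension $n$.
\end{defn}

Equivalently, $\psi^*\CC(X)$ and $\psi'^*\CC(X)$ have the same algebraic closure. So being linked is an equivalence relation. By implicit differentiation, if $\psi$ and $\psi'$ are linked then the elements of $K_{\psi'}$ are algebraic over $K_\psi$.

Let $\Comm(\Gamma)$ be the commensurator of $\Gamma$ in $\PU(n,1)$.

\begin{lemma}\label{lem:etale}
Let $\psi,\psi'$ be linked, and let $Z$ be the normalization of the Zariski closure of the image of $(\psi,\psi')$. There is $\gamma\in\Comm(\Gamma)$ such that $Z=(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash\BB^n$, mapping to $X\times X$ by $z\mapsto(z,\gamma z)$.
\end{lemma}

\begin{proof}
Both projections $\pr_1,\pr_2:Z\to X$ are dominant, so they are \'etale on a dense Zariski open $Z'$. The two projective structures induced on $Z'$ agree on a non-empty analytic open set, and hence on all of $Z'$.

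Let $z\in Z$. Choose injective developing maps $d_i$ near $\pr_i(z)$ and a small connected neighbourhood $N$ of $z$. Since $Z$ is normal, $N\cap Z'$ is connected. So there is a single $\delta\in G$ with $d_2\pr_2=\delta d_1\pr_1$ on $N\cap Z'$, and by continuity on $N$. Thus $N$ maps into the graph of the local isomorphism $d_2^{-1}\delta d_1$, which is a manifold of dimension $n$. This map has finite fibres and is generically injective, so it is an open immersion. Therefore both projections are \'etale at $z$.

Being proper, the projections are finite \'etale. Lifting them to universal covers gives $Z=\Gamma'\backslash\BB^n$ and $\gamma\in\PU(n,1)$, where $\Gamma'$ has finite index in both $\Gamma$ and $\gamma^{-1}\Gamma\gamma$. Since $Z$ is birational to its image in $X\times X$, we have $\Gamma'=\Gamma\cap\gamma^{-1}\Gamma\gamma$.
\end{proof}

\subsection{Independence}

We use the following case of \cite[Theorem A]{BCFN}.

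\begin{thm}[Bl\'azquez-Sanz, Casale, Freitag, Nagloo]\label{thm:AS}
Let $S$ be a smooth irreducible complex variety and $M$ a connected semisimple group. Let $Q\to S$ be an $M$-torsor with an integrable algebraic connection whose monodromy is Zariski dense. Let $\sigma:(\CC^n,0)\to Q$ be a germ of an immersion into a horizontal leaf, whose projection to $S$ is Zariski dense. Then the Zariski closure of the image of $\sigma$ has dimension at least $n+\dim M$.
\end{thm}

\begin{prop}\label{prop:indep}
Let $\psi_0,\dots,\psi_m$ be charts, no two of which are linked. Then the image of $(e_{\psi_0},\dots,e_{\psi_m})$ is Zariski dense in $\Fr^{m+1}$.
\end{prop}

\begin{proof}
Let $S$ be the smooth locus of the Zariski closure of the image of $(\psi_0,\dots,\psi_m)$ in $X^{m+1}$. After moving the origin slightly, we may assume that the germ lands in $S$. Let $Q$ be the restriction of $P^{m+1}$ to $S$. Let $M\subset G^{m+1}$ be the identity component of the Zariski closure of its monodromy.

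We first show that $M=G^{m+1}$. A dominant map of smooth varieties induces a map of fundamental groups whose image has finite index. So $M$ surjects onto each factor, by {\bf A2}. Since $G$ is simple, it suffices to show that $M$ surjects onto each pair of factors \cite[\S5.2]{Rib}.

Suppose this fails for a pair $(i,j)$. By Goursat's lemma, the image of $M$ in $G\times G$ is the graph of an automorphism. Let $S'$ be a projective resolution of the Zariski closure of the image of $(\psi_i,\psi_j)$. The Zariski closure of the monodromy on $S'$ has this graph as its identity component, so it meets $1\times G$ in a finite group.

Since $\psi_i$ and $\psi_j$ are not linked, $\dim S'>n$. So there is a smooth connected projective curve $B\to S'$ whose first projection to $X$ is constant and whose second projection $c$ is not. The monodromy on $B$ lies in $1\times G$, so it is finite. After replacing $B$ by a finite \'etale cover, it is trivial. The developing maps along $c$ then glue to a morphism $d:B\to\PP^n$ with $c^*T_X\cong d^*T_{\PP^n}$. The left side has negative degree, since the canonical bundle of a compact ball quotient is ample. The right side has non-negative degree. This contradiction proves that $M=G^{m+1}$.

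The section $s$ defines a $G$-equivariant morphism $D:P\to\PP^n$. Its fibre over a point is a torsor over $X$ under the stabilizer of that point, so it is irreducible of dimension $\dim G$. Hence the fibre product
\[
W=P\times_{\PP^n}\cdots\times_{\PP^n}P\subset P^{m+1}
\]
is irreducible of dimension $n+(m+1)\dim G$. Each $\psi_i$ has a horizontal lift $\tilde\psi_i$ to $P$ with $D\tilde\psi_i(t)=t$. The germ $(\tilde\psi_0,\dots,\tilde\psi_m)$ lies in $W$, and by Theorem \ref{thm:AS} it is Zariski dense in $W$.

Finally, a point $z\in P$ over $x\in X$ with $D(z)\in\CC^n$ determines a frame of $T_xX$, by pulling back the $\partial/\partial t_i$ along the horizontal space at $z$. This defines a morphism $D^{-1}(\CC^n)\to\Fr$ that takes $\tilde\psi_i$ to $e_{\psi_i}$. It is surjective on each fibre of $D$, because the stabilizer of a point of $\PP^n$ acts on the tangent space through all of $\GL_n$. So the resulting rational map from $W$ to $\Fr^{m+1}$ is dominant, which proves the proposition.
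\end{proof}

\begin{cor}\label{cor:indep}
Suppose that the chart $\psi_0$ is linked to none of the charts $\psi_1,\dots,\psi_m$. If $F_i\in\CC[[t]]$ is algebraic over $K_{\psi_i}$ for each $i$, and $F_0=F_1+\dots+F_m$, then $F_0\in\CC$.
\end{cor}

\begin{proof}
Choose one representative from each class of linked charts among $\psi_1,\dots,\psi_m$. Let $K'$ be the compositum of their fields. Then $F_0$ is algebraic over both $K_{\psi_0}$ and $K'$. By Proposition \ref{prop:indep}, these two fields are algebraically independent over $\CC$.
\end{proof}

\section{Classicality}

\subsection{The main theorem}

Assume {\bf A1}--{\bf A3}. A formal developing map at a point of $X(\bar L)$ becomes, under $\bar L\cong\CC$, the Taylor series of a holomorphic one. Its formal inverse is therefore a chart, and \S3 applies to it.

Let $f$ be a $p$-adic form and $\psi$ a chart centred at a point of $X^\circ(\bar L)$. We obtain a formal expansion $f\circ e_\psi\in E\otimes\CC[[t]]$.

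\begin{lemma}\label{lem:expansion}
Let $f$ be algebraic. Then the coordinates of $f\circ e_\psi$ are algebraic over $K_\psi$. If they are constant, then $f$ is constant.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:indep} with $m=0$, no non-zero rational function on $\Fr$ vanishes along $e_\psi$. This gives the first assertion.

For the second, let $u$ be a coordinate of $f$ minus its constant value along $e_\psi$. Suppose $u\neq0$. Since $\Fr^\circ$ is smooth and geometrically connected, $u$ satisfies an equation $a_du^d+\dots+a_0=0$ with $a_i\in\bar L(\Fr)$ and $a_0\neq0$. Restricting to $e_\psi$ gives $a_0\circ e_\psi=0$, a contradiction.
\end{proof}

We say that $\varphi^j$ is \emph{algebraic} if the Zariski closure of its graph in $X\times X$ has dimension $n$.

\begin{lemma}\label{lem:margulis}
If $\varphi^j$ is algebraic for some $j\geq1$, then $\Gamma$ is arithmetic.
\end{lemma}

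\begin{proof}
Pullback by $\varphi^j$ preserves the algebraic closure of $\bar L(X)$ in the field of meromorphic functions on $X^\circ$. So $\varphi^{jr}$ is algebraic for every $r\geq1$. Let $Z_r$ be the normalization of the Zariski closure of its graph.

Since $X^\circ$ is smooth and geometrically connected, that closure is also the closure of $(\psi,\varphi^{jr}\psi)$ for any chart $\psi$ centred in $X^\circ$. By {\bf A3}, $\varphi^{jr}\psi$ is again a chart. Lemma \ref{lem:etale} therefore describes $Z_r$ by an element $\gamma\in\Comm(\Gamma)$. Each point of $X^\circ(\bar L)$ has $q^{njr}$ preimages under $\varphi^{jr}$, so
\[
q^{njr}\leq\deg(\pr_2:Z_r\to X)=[\gamma^{-1}\Gamma\gamma:\Gamma\cap\gamma^{-1}\Gamma\gamma]\leq[\Comm(\Gamma):\Gamma].
\]
Thus $\Gamma$ has infinite index in its commensurator. By Margulis's theorem \cite[Chapter IX]{Mar}, it is arithmetic.
\end{proof}

\begin{thm}\label{thm:main}
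Assume {\bf A1}--{\bf A3}, and suppose that $\Gamma$ is not arithmetic.
\begin{enumerate}
\item Let $f_0,\dots,f_m$ be algebraic $p$-adic forms of weight $\kappa$ such that
\[
f_0=\U f_1+\U^2f_2+\dots+\U^mf_m.
\]
Then $f_0$ is constant.

\item Every non-constant $p$-adic form of finite slope is transcendental.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $x\in X^\circ(\bar L)$ and a chart $\psi_0$ centred at $x$. For $1\leq j\leq m$ and $y\in\varphi^{-j}(x)$, let $\psi_{j,y}$ be the formal germ centred at $y$ with $\varphi^j\psi_{j,y}=\psi_0$. It is a chart, because $\varphi$ is projective. The definition of $\U$ gives
\[
f_0\circ e_{\psi_0}=\sum_{j=1}^m\ \sum_{y\in\varphi^{-j}(x)}f_j\circ e_{\psi_{j,y}}.
\]

Suppose that $\psi_0$ were linked to some $\psi_{j,y}$. Then the graph of $\varphi^j$ would lie in an $n$-dimensional subvariety of $X\times X$, first formally at $y$ and then everywhere by connectedness. This contradicts Lemma \ref{lem:margulis}.

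So $\psi_0$ is linked to none of the $\psi_{j,y}$. By Lemma \ref{lem:expansion} we may apply Corollary \ref{cor:indep} to each coordinate, and we find that $f_0\circ e_{\psi_0}$ is constant. By Lemma \ref{lem:expansion} again, $f_0$ is constant. This proves (1).

If $A(\U)f=0$ and $A(0)\neq0$, then $f=\sum_{j\geq1}c_j\U^jf$ for suitable constants $c_j$. So (2) follows from (1).
\end{proof}

\subsection{Curves}

We return to the setting of \S\ref{ss:curves}. There the supersingular annuli let us treat the eigenvalue zero as well.

\begin{prop}\label{prop:zero}
If $\Gamma$ is not arithmetic, then every non-zero $p$-adic form $f$ with $\U f=0$ is transcendental.
\end{prop}

\begin{proof}
Suppose that $f$ is algebraic. It is not constant, since $\U$ multiplies constants by $p$. In the notation of the last proof we have $\sum_yf\circ e_{\psi_{1,y}}=0$. By Corollary \ref{cor:indep} and Lemma \ref{lem:expansion}, two of the $p$ charts $\psi_{1,y}$ are linked.

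By Margulis's theorem, $\Comm(\Gamma)\backslash\BB^1$ is a compact Riemann surface. Let $h$ be the pullback to $X$ of a non-constant rational function on it. By Lemma \ref{lem:etale}, we have $h\psi=h\psi'$ whenever $\psi$ and $\psi'$ are linked. Consider the meromorphic function $h_1=h\circ\pi\circ w^{-1}$ on $Y(0,1]$. It agrees on two of the sheets of $Y[1,1]\to X^\circ$ near $x$.

For a connected finite \'etale cover, the characteristic polynomial of a meromorphic function is a power of its minimal polynomial. The cover $Y[1-r/p,1]\to X[0,r]$ is connected of prime degree $p$, and the characteristic polynomial of $h_1$ has a repeated root. So $h_1$ descends along this cover, for small $r>0$. Over a supersingular disc, $Y$ is connected of degree $p+1$. The characteristic polynomial there has a root of multiplicity at least $p$, so $h_1$ descends to the disc too.

These functions glue to a meromorphic, hence rational, function $h_2$ on $X$ with $h_1=h_2\circ\pi$. Then $h=h_2\circ\varphi$ on $X^\circ$. So $\varphi$ is algebraic, contrary to Lemma \ref{lem:margulis}.
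\end{proof}

We now show that Coleman's theorem itself has a stronger consequence than arithmeticity. This argument does not use \S3.

\begin{lemma}\label{lem:wf}
Let $f$ be a classical section of $\Omega^k$ such that $\U f$ is also classical. Then $w_*f$ extends from $Y(0,1]$ to $Y$.
\end{lemma}

\begin{proof}
Let $F\in H^0(Y,\Omega^k)$ extend $\U f$. Since $Y[0,1)$ is connected, $F$ is given by \eqref{eq:U} on all of $Y[0,1)$. On $Y(0,1)$ we therefore have
\[
w_*f+F=\pi^*\pi_*(w_*f).
\]
The left side is defined on $Y(0,1]$.

Fix a small $r>0$. On $X[0,r]$, let $T$ be $1/p$ times the trace of $w_*f+F$ along $Y[1-r/p,1]\to X[0,r]$. On the supersingular discs, let $T=\pi_*(w_*f)$. The displayed identity shows that the two definitions agree on the overlap. The two regions form an admissible covering of $X$, so $T\in H^0(X,\Omega^k)$. The global section $\pi^*T-F$ agrees with $w_*f$ on $Y(0,1)$, and hence on the connected space $Y(0,1]$.
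\end{proof}

\begin{thm}\label{thm:w}
Suppose that, for one integer $k\geq4$, every overconvergent generalized eigenform in $\Omega^k$ of slope at most $k-\frac12$ is classical. Then $w$ extends to an automorphism of $Y$.
\end{thm}

\begin{proof}
These forms span a $\U$-stable subspace $W\subset H^0(Y,\Omega^k)$. By Proposition \ref{prop:count}, $\dim W\geq p(2k-1)(g-1)$. The linear system $W$ maps $Y$, with some degree $d$, onto a non-degenerate curve in a projective space of dimension $\dim W-1$. That curve has degree at least $\dim W-1$, so
\[
d\,(\dim W-1)\leq\deg\Omega_Y^k=2k(p+1)(g-1).
\]
If $d\geq2$, this gives $(k(p-1)-p)(g-1)\leq1$, which is false for $k\geq4$. So $d=1$, and the ratios of elements of $W$ generate the function field of $Y$.

By Lemma \ref{lem:wf}, $w_*$ maps this function field into itself. Thus $w^{-1}$ extends to a non-constant morphism $Y\to Y$. It is an automorphism because $g_Y\geq2$.
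\end{proof}

\begin{rem}
The extended $w$ exchanges $Y[0,0]$ and $Y[1,1]$. The pair $(\pi,\pi w)$ is then an algebraic \'etale correspondence of bidegree $(p+1,p+1)$ on $X$ that contains the graph of $\varphi$. It plays the role of the Hecke correspondence $T_p$.
\end{rem}

\section{Applications}

\subsection{Fermat curves}

Let $\ell\geq5$ be a prime. Let $X$ be the Fermat curve $u^\ell+v^\ell=1$, of genus $g=(\ell-1)(\ell-2)/2$. The function $t=u^\ell$ makes it a cover of $\PP^1$ ramified only over $0,1,\infty$, with all ramification indices there equal to $\ell$. So $\Gamma$ has finite index in the triangle group of signature $(\ell,\ell,\ell)$. By Takeuchi's classification \cite{Ta1}, this group is not arithmetic for primes $\ell\geq11$.

Let $A_t$ be the Jacobian of the curve
\[
y^\ell=x^{(\ell+1)/2}(x-1)^{(\ell+1)/2}(x-t)^{(\ell-3)/2}.
\]
It has an action of $\ZZ[\zeta_\ell]$. The eigenspace $H$ in its de Rham cohomology that contains $dx/y$ has rank two and Hodge numbers $(1,1)$; see \cite{DM}. The periods of $dx/y$ satisfy a hypergeometric equation. At each of $0,1,\infty$, its exponents lie in $\frac1\ell\ZZ$ and differ by $1/\ell$.

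The local monodromies of $H$, and of its Galois conjugates, thus become trivial on $X$. So $A_t$ extends to an abelian scheme $A$ over $X_{\QQ(\zeta_\ell)}$. The period map of $H$ is the Schwarz map with angles $\pi/\ell$. It is a local isomorphism at every point of $X$, so the Kodaira--Spencer map of $H$ is an isomorphism.

All of this spreads out over $\ZZ[\zeta_\ell,1/N]$ for some $N$. If $p\equiv1\pmod\ell$ and $p\nmid N$, this ring embeds in $\ZZ_p$. The summand of $A[p^\infty]$ corresponding to $H$ is then versal. Proposition \ref{prop:count}, Theorem \ref{thm:main} and Proposition \ref{prop:zero} give the following.

\begin{thm}
Let $\ell\geq11$ be prime, and let $p\equiv1\pmod\ell$ be a sufficiently large prime. For every $k\geq2$, the Fermat curve of degree $\ell$ over $\ZZ_p$ has at least $p(2k-1)(g-1)$ linearly independent overconvergent generalized eigenforms of weight $2k$ and slope at most $k-\frac12$. Every non-zero form of weight $2k$ that has finite slope, or is killed by $\U$, is transcendental. In particular, none of these forms is classical.
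\end{thm}

\subsection{Mochizuki's canonical curves}

Let $p$ be odd and $g\geq2$. We recall the following from \cite[Chapters II--IV]{Mo1}. The curves of genus $g$ that admit an ordinary nilpotent indigenous bundle form a dense open subset of the moduli space in characteristic $p$. Such a pair over $\FF_q$ has a canonical lift to the Witt vectors $W(\FF_q)$. The lift is a curve $X$ with a projective structure. On the ordinary locus of $X$ there is a canonical lift of absolute Frobenius, which is \'etale and projective on the generic fibre.

The $[\FF_q:\FF_p]$-th iterate of this lift satisfies {\bf A3}, and {\bf A2} holds by Remark \ref{rem:dense}. Up to isomorphism over $\bar\QQ_p$ there are infinitely many canonical curves of genus $g$, since infinitely many special fibres occur. On the other hand, there are only finitely many arithmetic curves of genus $g$ \cite{Ta2,Mo2}. Theorem \ref{thm:main} gives the following.

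\begin{thm}
Fix an odd prime $p$ and $g\geq2$. Outside finitely many isomorphism classes of curves over $\bar\QQ_p$, every non-constant $p$-adic form of finite slope on a canonical curve of genus $g$ is transcendental.
\end{thm}

\subsection{Deligne--Mostow surfaces}

Deligne and Mostow \cite{DM} obtain cocompact non-arithmetic lattices in $\PU(2,1)$ as monodromy groups of families of cyclic covers of $\PP^1$. One example has weights $(4,4,5,5,6)/12$. Let $\Gamma$ be a sufficiently small torsion-free subgroup of finite index in such a lattice, and put $X=\Gamma\backslash\BB^2$.

The primitive parts of the Jacobians give an abelian scheme over $X$ with an action of a cyclotomic ring \cite{CW}. One eigenspace $H$ of its de Rham cohomology has rank three and a Hodge subbundle of rank one. Its period map is the inclusion $\BB^2\subset\PP^2$. So its Kodaira--Spencer map is an isomorphism, and its projective monodromy is Zariski dense by Borel's density theorem.

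These data spread out over a finitely generated subring $R\subset\CC$ containing the relevant roots of unity. By \cite{Cas}, $R$ embeds in $\ZZ_p$ for infinitely many $p$. Choose the isomorphism $\bar\QQ_p\cong\CC$ compatibly with such an embedding. Then $H$ comes from a versal $p$-divisible group, and Proposition \ref{prop:A3} and Theorem \ref{thm:main} apply.

\begin{thm}
For infinitely many primes $p$, the surface $X$ has a model over $\ZZ_p$ with a versal $p$-divisible group of height three and dimension one. On its ordinary locus, every non-constant $p$-adic form of finite slope, of any scalar or vector weight $\kappa$, is transcendental.
\end{thm}

\end{document}
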